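\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\CRsing}{CRsing}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\title[Polynomially convex embeddings by polynomial maps]{Polynomially convex embeddings of real manifolds by generic polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

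\begin{document}

\begin{abstract}
Arosio, Samuelsson Kalm and Wold proved that a closed smooth manifold $M$ of dimension $n\leq 11$ has a polynomially convex embedding in $\C^{n+1}$ whose CR-singular set is a totally real submanifold. We give a short proof of their theorem. If $M$ is realized as a real algebraic set, then almost every polynomial map of large degree has the required properties. The proof of polynomial convexity consists of a dimension count and Nakayama's lemma, and it is valid for every $n$. It therefore also answers the question of Izzo and Stout in all dimensions, and shows that $n+1$ smooth functions generate the continuous functions on $M$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed (compact, without boundary) $C^\infty$-manifold of dimension $n\geq 1$. Izzo and Stout \cite[Question~4]{IS} asked for the least $m$ such that all such manifolds have smooth embeddings in $\C^m$ with polynomially convex image. This number is called the polynomially convex embedding dimension. The purpose of this note is to give a short proof that it equals $n+1$. This was known for $n\leq 11$, but the argument needs no restriction on $n$.

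A homological obstruction rules out $m=n$, even for topological embeddings \cite[Corollary~2.3.5]{St}, and Vodovoz--Zaidenberg \cite{VZ} found polynomially convex topological embeddings in $\C^{n+1}$. In the smooth case, the work of Forstneri\v{c}--Rosay \cite{FR} and Forstneri\v{c} \cite{Fo} allows $m=\lfloor 3n/2\rfloor$. Gupta--Shafikov lowered this by one \cite{GS1,GS2}, and later to $\lfloor 5n/4\rfloor$ \cite{GS3}. Arosio, Samuelsson Kalm and Wold \cite{ASKW1} obtained $m=n+1$ for $n\leq 11$ and $m=\lfloor 5n/4\rfloor-1$ for $n\geq 12$.

\smallskip

A compact set $K\subset\C^m$ is \emph{polynomially convex} if every $z\notin K$ satisfies $|p(z)|>\sup_K|p|$ for some holomorphic polynomial $p$. A submanifold of $\C^m$ is \emph{totally real} if none of its tangent spaces contains a complex line. For an embedding $f\colon M\to\C^m$, we write $\CRsing f$ for the set of $x\in M$ such that $df_x(T_xM)$ does contain a complex line, and $\C[f]$ for the algebra of polynomials in the components of $f$. The theorem that we reprove is the following.

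\begin{theorem}[{\cite[Theorem~1.1]{ASKW1}}]\label{main}
If $n\leq 11$, then $M$ admits a smooth embedding $f\colon M\to\C^{n+1}$ such that
\begin{itemize}
\item[(a)] $f(M)$ is polynomially convex;
\item[(b)] $\CRsing f$ is a closed smooth submanifold of codimension $4$ in $M$, possibly empty, and its image under $f$ is totally real and polynomially convex.
\end{itemize}
\end{theorem}

It is the case $m=n+1$, $n\leq 11$ of a statement that takes no more work to prove.

\begin{theorem}\label{general}
Let $m>n$. The embeddings $f$ with the following properties are dense in $C^\infty(M,\C^m)$.
\begin{itemize}
\item[(a)] $\C[f]$ is dense in $C(M,\C)$, and every compact subset of $f(M)$ is polynomially convex.
\item[(b)] If $n<4(m-n+2)$, then $\CRsing f$ is a closed smooth submanifold of codimension $2(m-n+1)$ in $M$, possibly empty, and its image under $f$ is totally real.
\end{itemize}
\end{theorem}

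The choice $n\geq 12$, $m=\lfloor 5n/4\rfloor-1$ recovers \cite[Theorem~1.3]{ASKW1}. Part (a) and the obstruction mentioned above settle the cases left open there.

\begin{corollary}\label{cor}
For every $n\geq 1$, the polynomially convex embedding dimension is $n+1$, and the uniform algebra $C(M,\C)$ has $n+1$ smooth generators.
\end{corollary}

The proofs in \cite{ASKW1} and \cite{GS3} first put the CR-singular set in good position and then remove the polynomial hull one stratum at a time. For this they need perturbation theorems for totally real sets \cite{LW,AW,ASKW2}, and the density of $\C[f]$ is deduced afterwards, in \cite{ASKW1} from the approximation theorem of \cite{SW}. We use none of these results. We prove the density of $\C[f]$ first, without reference to CR singularities, and polynomial convexity is an immediate consequence. Apart from textbook algebra, analysis and transversality, the only input is the Nash--Tognoli theorem.

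Here is the idea. Let $M$ be algebraic and let $f$ be a generic polynomial map. Suppose that a measure $\mu\neq0$ annihilates $\C[f]$, and let $Z$ be the complex Zariski closure of its support. If $f|_Z$ is an embedding over one point of $f(Z)$, then some $q\not\equiv 0$ on $Z$ multiplies all polynomials on $Z$ into $\C[f]$, and the Stone--Weierstrass theorem gives a contradiction. Otherwise, a general point of $Z$ shares its image with another one. Passing alternately to such a partner and to its complex conjugate produces a chain in $Z$. Each step has $2n$ real degrees of freedom and is subject to $2m>2n$ real equations, so for generic $f$ the chain can neither close up nor go on forever.

\smallskip

Section~\ref{prel} sets up the space of polynomial maps. Section~\ref{cr} deals with the CR-singular set and Section~\ref{dense} with the density of $\C[f]$; these two sections are independent of each other. The theorems are deduced in Section~\ref{proofs}.

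\begin{remark}
Several ingredients have precedents. The codimension counts in Section~\ref{cr} are those of \cite{ASKW1}, and the use of the complexified differential follows \cite{GS3}; only the computation is shorter here. Finite polynomial maps of an algebraic model are a tool of Akbulut--King \cite{AK} and Banecki \cite{Ba}. The function $q$ is a classical universal denominator, and the standard argument by Nakayama's lemma that produces it also appears in \cite[Section~2]{Ba}. Confining annihilating measures to smaller subvarieties is the method of Anderson--Izzo--Wermer \cite{AIW}, who assume polynomial convexity. Counts of multiple points are familiar from generic projections \cite{Ma}, and the chains above recall the involutions of Moser--Webster \cite{MW}. What appears to be new is Lemma~\ref{single} and its use for polynomial approximation.
\end{remark}

\section{Preliminaries and notation}\label{prel}

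The Nash--Tognoli theorem \cite{Na,To}, \cite[Theorem~14.1.10]{BCR}, states that every closed smooth manifold is diffeomorphic to a nonsingular algebraic subset of some $\R^N$. We identify $M$ with such a set and let $V$ be its Zariski closure in $\C^N$. Then $\dim_\C V=n$ and $V\cap\R^N=M$. In particular, $V$ is a finite union of complex manifolds of dimension at most $n$. Let $\sigma$ be complex conjugation on $\C^N$, and call a set $W$ \emph{symmetric} if $\sigma W=W$. The Zariski closure of any subset of $\R^N$ is symmetric. The coordinate ring of an algebraic set $Z$ is denoted by $\C[Z]$.

Fix $m>n$ and $d\geq 2n+3$, and let $E$ be the vector space of polynomial maps $\C^N\to\C^m$ of degree at most $d$. A property holds for \emph{generic} $f$ if it holds for all $f\in E$ outside a set of Lebesgue measure zero.

\begin{lemma}\label{sard}
Let $Y$ be a smooth manifold, and let $L_y\colon E\to G$ be surjective $\R$-linear maps that depend smoothly on $y\in Y$. Let $\Gamma$ be a submanifold of the vector space $G$. For generic $f$, the map $y\mapsto L_yf$ is transverse to $\Gamma$. In particular, it misses $\Gamma$ if $\dim_\R Y<\codim_\R\Gamma$.
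\end{lemma}

\begin{proof}
The map $(f,y)\mapsto L_yf$ is a submersion, so this is the parametric transversality theorem \cite[Chapter~2, \S3]{GP}.
\end{proof}

We apply the lemma to two kinds of surjections. First, by Lagrange interpolation, the values of $f\in E$ at up to $2n+4$ distinct points of $\C^N$ can be prescribed freely. Second, $M$ is covered by finitely many charts, each given by $n$ of the coordinates of $\R^N$. In such a chart, the first and second derivatives of $f|_M$ at a point can be prescribed freely, since $d\geq 2$.

We say that $f$ is \emph{finite} on an algebraic set $Z$ if $\C[Z]$ is a finitely generated $\C[f]$-module. In that case $f$ is finite on all algebraic subsets of $Z$, it maps them onto algebraic sets of the same dimension, and $f|_Z$ has finite fibers. The Noether normalization theorem says that a linear map $\C^L\to\C^n$ is finite on a given $n$-dimensional algebraic set $X\subset\C^L$ if its kernel has no point at infinity in common with $X$, and that this holds for all linear maps outside a proper algebraic subset. For these facts see \cite[Chapter~1, \S\S5--6]{Sh}.

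\begin{lemma}\label{emb}
A generic $f$ is finite on $V$ and restricts to an embedding of $M$.
\end{lemma}

\begin{proof}
Re-embed $V$ using all monomials of degree at most $d$ as coordinates. Then $E$ becomes the space of linear maps to $\C^m$, and Noether normalization shows that for generic $f$ the first $n$ components already form a finite map on $V$. Next, apply Lemma~\ref{sard} with $\Gamma=\{0\}\subset\C^m$ to $f(x)-f(y)$, for distinct $x,y\in M$, and to $df_x(a)$, for $0\neq a\in T_xM$. Both parameter spaces have dimension $2n<2m$, so a generic $f|_M$ is an injective immersion.
\end{proof}

\section{Making $\CRsing f$ smooth and totally real}\label{cr}

\begin{proposition}\label{crprop}
Let $c=m-n+1$ and assume that $n<4(c+1)$. For generic $f$, the set $S=\CRsing f$ is a closed submanifold of codimension $2c$ in $M$, possibly empty, and $f(S)$ is totally real.
\end{proposition}

\begin{proof}
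We may assume that $f$ embeds $M$, and we work in one of the charts above. Extend the first and second derivatives of $f|_M$ at $x$ to a $\C$-linear map $A_x\colon\C^n\to\C^m$ and a symmetric $\C$-bilinear map $H_x\colon\C^n\times\C^n\to\C^m$. For $a,b\in\R^n$, the equation $A_x(a+ib)=0$ means that $A_xb=iA_xa$. As $A_x$ is injective on $\R^n$, it follows for every subspace $T\subset\R^n$ that
\begin{equation}\label{line}
A_x(T)\text{ contains a complex line}\iff \ker A_x\cap(T+iT)\neq 0.
\end{equation}
In particular $S=\{x:\ker A_x\neq0\}$, which is closed.

The complex $m\times n$ matrices with $j$-dimensional kernel form a submanifold $\Sigma_j$ of real codimension $2j(m-n+j)$. For $j\geq2$ this is at least $4(c+1)>n$. By Lemma~\ref{sard}, for generic $f$ the map $x\mapsto A_x$ misses these $\Sigma_j$ and is transverse to $\Sigma_1$. So $S$ is a submanifold of codimension $2c$, and $\ker A_x$ is a smooth line bundle over $S$.

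Let $\Sigma\subset\Sigma_1$ be the open set of matrices $A$ whose kernel is spanned by a vector $v$ such that $v$ and $\bar v$ are linearly independent. Consider the set of pairs, with $H$ symmetric bilinear,
$$
\Gamma=\{(A,H):\ A\in\Sigma,\ \ H(v,v)\in\im A,\ \ H(\bar v,v)\in\im A\}.
$$
For fixed $A\in\Sigma$ the two vectors $H(v,v)$ and $H(\bar v,v)$ can be chosen arbitrarily, and $\im A$ has complex codimension $c$. Hence $\Gamma$ is a vector bundle over $\Sigma$, and its real codimension among all pairs is $2c+4c$. Since $c\geq2$, we have $6c\geq4(c+1)>n$. By Lemma~\ref{sard}, for generic $f$ no pair $(A_x,H_x)$ lies in $\Gamma$.

Suppose that $f(S)$ is not totally real at $f(x)$. By \eqref{line}, $\ker A_x$ is spanned by some $v=a+ib$ with $a,b\in T_xS$. Since $v$ is not a multiple of a real vector, $A_x\in\Sigma$. Extend $v$ to a local section of $\ker A$ over $S$. Differentiating $Av=0$ in the direction $t\in T_xS$ gives
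$$
H_x(t,v)=-A_x(\partial_tv)\in\im A_x.
$$
Taking $t=a$ and $t=b$ we get $(A_x,H_x)\in\Gamma$, a contradiction.
\end{proof}

\section{Making $\C[f]$ dense}\label{dense}

Given $f$ and a set $W\subset V$, call a point $x\in W$ \emph{single in $W$} if no other point of $W$ is mapped to $f(x)$. The point of the next lemma is that one choice of $f$ works for all $W$.

\begin{lemma}\label{single}
For generic $f$, every nonempty symmetric set $W\subset V$ has a single point.
\end{lemma}

\begin{proof}
We first claim that for generic $f$, every symmetric set $F\subset V$ with $s\leq 2n+4$ points satisfies
\begin{equation}\label{count}
2m\,\bigl(s-|f(F)|\bigr)\leq ns.
\end{equation}
List $F$ as $(x_1,\dots,x_r,y_1,\sigma y_1,\dots,y_p,\sigma y_p)$, with $x_i\in M$, $y_j\in V\setminus M$ and $r+2p=s$. For fixed $r$ and $p$, such lists with distinct entries form a finite union of manifolds of real dimension at most $nr+2np=ns$. Given a partition of $\{1,\dots,s\}$ into $t$ blocks, the elements of $(\C^m)^s$ that are constant on each block form a subspace of real codimension $2m(s-t)$. If this exceeds $ns$, then by Lemma~\ref{sard} a generic $f$ maps no list into that subspace. There are finitely many choices of $r$, $p$ and the partition, so the claim follows.

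Fix such an $f$. If $F$ has $\ell$ single points, then $|f(F)|\leq\ell+(s-\ell)/2$. Now \eqref{count} gives $m(s-\ell)\leq ns$, and since $m\geq n+1$,
\begin{equation}\label{few}
s\leq(n+1)\ell.
\end{equation}

Consider the nonempty symmetric sets $F\subset W$ that have at most $2n+4$ points and at most two single points. Any set $\{w,\sigma w\}$ with $w\in W$ is one of them. Choose such an $F$ with as many points as possible. By \eqref{few}, $|F|\leq 2n+2$ and $F$ has a single point $x$.

We show that $x$ is single in $W$. If not, there is $y\in W\setminus F$ with $f(y)=f(x)$. The symmetric set $F'=F\cup\{y,\sigma y\}$ has at most $2n+4$ points. Neither $x$ nor $y$ is single in $F'$, so in passing from $F$ to $F'$ we lose the single point $x$ and gain at most the single point $\sigma y$. Thus $F'$ has at most two single points, which contradicts the choice of $F$.
\end{proof}

For the rest of this section, $f$ is finite on $V$ and satisfies the conclusion of Lemma~\ref{single}.

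\begin{lemma}\label{denom}
Let $Z\subset V$ be a nonempty symmetric algebraic set. Let $\B=\C[Z]$, and let $\A\subset\B$ consist of the restrictions of the elements of $\C[f]$. Then there is a nonzero $q\in\A$ with $q\B\subset\A$.
\end{lemma}

\begin{proof}
We first find a point that is single in $Z$ and at which $f|_Z$ is an immersion. Let $R_0$ be the algebraic set of those $x\in Z$ where $df_x$ is not injective on the Zariski tangent space $T_xZ$. It contains no irreducible component of $Z$. Indeed, the rank theorem would otherwise give a fiber of $f|_Z$ of positive dimension. So $R_0$ is empty or $\dim R_0<\dim Z$. Since $f$ is finite on $Z$, the same is true of each of the algebraic sets
$$
R_{k+1}=Z\cap f^{-1}\bigl(f(R_k\cup\sigma R_k)\bigr),\qquad k\geq0.
$$
By Baire's theorem, $W=Z\setminus\bigcup_kR_k$ is nonempty. By construction, $W$ is symmetric and is a union of fibers of $f|_Z$. Lemma~\ref{single} gives a point $x$ that is single in $W$, hence single in $Z$, and $x\notin R_0$.

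Let $\nn\subset\B$ be the maximal ideal of $x$, and let $\mm\subset\A$ be the ideal generated by the functions $f_j-f_j(x)$. Since $x\notin R_0$, these functions span $\nn/\nn^2$. Thus $\nn=\mm\B+\nn^2$, and by iteration $\nn=\mm\B+\nn^k$ for all $k$. Since $x$ is the only common zero of $\mm\B$ in $Z$, the Nullstellensatz gives $\nn^k\subset\mm\B$ for large $k$. Hence $\nn=\mm\B$, and so $\B=\A+\mm\B$.

The finitely generated $\A$-module $\B/\A$ therefore satisfies $\mm(\B/\A)=\B/\A$. By Nakayama's lemma \cite[Corollary~2.5]{AM}, it is annihilated by some $q\in1+\mm$. Then $q\B\subset\A$ and $q(x)=1$.
\end{proof}

\begin{proposition}\label{denseprop}
The algebra $\C[f]$ is dense in $C(M,\C)$.
\end{proposition}

\begin{proof}
If not, some complex measure $\mu\neq0$ on $M$ annihilates $\C[f]$. The Zariski closure $Z\subset V$ of $\supp\mu$ is nonempty and symmetric; take $q$ as in Lemma~\ref{denom}. For every polynomial $p$ on $\C^N$, the product $pq$ agrees on $Z$ with an element of $\C[f]$, so $\int pq\,d\mu=0$. Since $M\subset\R^N$, the polynomials $p$ are dense in $C(M,\C)$ by the Stone--Weierstrass theorem. Hence $q\mu=0$. Then $q$ vanishes on $\supp\mu$, and therefore on $Z$, which is a contradiction.
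\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{general}}\label{proofs}

By Lemmas~\ref{emb} and \ref{single} and Propositions~\ref{crprop} and \ref{denseprop}, a generic $f\in E$ is an embedding of $M$ such that $\C[f]$ is dense in $C(M,\C)$ and Theorem~\ref{general}(b) holds. The degree $d$ can be taken arbitrarily large, and polynomial maps are dense in $C^\infty(M,\C^m)$ by the Weierstrass theorem with derivatives. So such embeddings are dense in $C^\infty(M,\C^m)$.

Let $f$ be one of them, let $K\subset f(M)$ be compact, and let $z\notin K$. By Tietze's extension theorem and the density of $\C[f]$, holomorphic polynomials are dense in $C(K,\C)$. The functions $g_j(w)=(\bar w_j-\bar z_j)/|w-z|^2$ are continuous on $K$ and satisfy $\sum_j(w_j-z_j)g_j=1$. If the polynomials $p_j$ are close enough to the $g_j$ on $K$, then
$$
p(w)=1-\sum_{j=1}^m(w_j-z_j)\,p_j(w)
$$
satisfies $\sup_K|p|<1=p(z)$. Thus $K$ is polynomially convex, and Theorem~\ref{general} is proved.

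Finally, let $m=n+1$. The condition in Theorem~\ref{general}(b) becomes $n<12$, and the codimension of $\CRsing f$ becomes $4$. Both $f(M)$ and its compact subset $f(\CRsing f)$ are polynomially convex by Theorem~\ref{general}(a). This proves Theorem~\ref{main}. \qed

\end{document}
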